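\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HFK}{\mathrm{HFK}}
\newcommand{\Br}{\mathfrak{Br}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
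\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\title{Matrix factorizations, $\gl(m|1)$-homology and knot Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the Oblomkov--Rozansky $\gl(m|k)$ link homology for $k\le 1$ in terms of Soergel bimodules. For $k=0$ it is the Khovanov--Rozansky $\gl(m)$ homology. For $m=k=1$ and any knot it is the sum of two copies of knot Floer homology.
\end{abstract}
\maketitle

\section{Introduction}

Oblomkov and Rozansky \cite{OR18,OR22} use matrix factorizations to attach to a braid $\beta\in\Br_n$ a complex of sheaves $\mathcal{T}r(\beta)$ on the Hilbert scheme of $n$ points in $\CC^2$. The monomial $x^my^k$ gives a Koszul differential on this complex. The main theorem of \cite{OR22} says that
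\[\HH_{m|k}(\beta)=\mathbb{H}(\mathcal{T}r(\beta),D_{x^my^k})\]
is a doubly graded invariant of the closure $L(\beta)$ which categorifies the quantum $\gl(m|k)$ invariant. That paper conjectures that Khovanov--Rozansky homology is a special case, and records the expectation that $\HH_{1|1}$ is related to Heegaard Floer homology. We prove the conjecture, and we confirm the expectation for knots.

Let $R=\CC[x_1,\dots,x_n]$ and $\ee=x_1\cdots x_n$. On a Bott--Samelson bimodule $B$ we write $x_i$ and $x_i'$ for the left and right actions. Define
\[B^{(m)}=\CC[\delta_1,\dots,\delta_n]\cdot B\subset B[\ee^{-1}],\qquad \delta_i=\frac{x_i'-x_i}{x_i^m}.\]
Applying this functor to each term of the Rouquier complex $T_\beta$ gives a complex $T^{(m)}_\beta$ of $R[\delta]$-modules. We write $\overline{\HH}_{m|k}$ for the reduced homology, obtained by taking the cone of $x_1$ before passing to homology.

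\begin{theorem}\label{thm:main}
Let $\beta\in\Br_n$. The following isomorphisms preserve both gradings, up to an overall shift.
\begin{enumerate}
\item For $m\ge1$, $\HH_{m|0}(\beta)$ is isomorphic to the Khovanov--Rozansky $\gl(m)$ homology of $L(\beta)$.
\item For $m\ge0$, $\HH_{m|1}(\beta)\cong H\bigl(T^{(m)}_\beta\otimes^L_{\CC[\delta]}\CC\bigr)$, where $\CC=\CC[\delta]/(\delta)$.
\item If $K=L(\beta)$ is a knot, then
\[\HH_{1|1}(\beta)\cong \HFK^-(K;\CC)\otimes\Lambda(\theta),\qquad \overline{\HH}_{1|1}(\beta)\cong\widehat{\HFK}(K;\CC)\otimes\Lambda(\theta).\]
\end{enumerate}
\end{theorem}

The two gradings are the weight $w$ and the cohomological degree $d$, with
\[\deg x=(1,0),\qquad \deg y=(-1,2).\]
In (1) they are half the quantum grading and the homological grading. In (2) the variable $\delta_i$ has weight $1-m$. In (3) the Alexander and Maslov gradings are $A=-w$ and $M=-2w-d$, and $\Lambda(\theta)$ is an exterior algebra on one generator with $(A,M)=(0,-1)$.

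\begin{corollary}\label{cor:ss}
For every knot $K$ there is a spectral sequence whose second page is the reduced HOMFLYPT homology of $K$ and which converges to $\widehat{\HFK}(K;\CC)$. Its $r$-th differential preserves the Alexander grading, raises the homological degree by $r$, and raises the Hochschild degree by $r-1$.
\end{corollary}

Part (1) is Conjecture 4.2.1 of \cite{OR22}. It is stated there with index $0|k$, in a subsection where the two matrices $X$ and $Y$ have exchanged roles. With the conventions of the rest of that paper, $\HH_{0|k}$ of the unknot is infinite-dimensional, so the index must be read as in (1). A related conjecture for torus knots is in \cite{GORS14}.

Dunfield, Gukov and Rasmussen \cite{DGR06} predicted differentials on HOMFLYPT homology that compute $\gl(m)$ homology and knot Floer homology. Rasmussen \cite{Ras15} constructed the former as spectral sequences. For the latter, the strongest result we know is due to Beliakova, Putyra, Robert and Wagner \cite{BPRW}. They link the two theories by two successive spectral sequences, passing through a $\gl_0$ homology which differs from $\widehat{\HFK}$. Manolescu \cite{Man14} proposed a route to a single spectral sequence, and Dowlin \cite{Dow15} matched the vertices of the two cubes of resolutions, leaving the edge maps open. Operators $d_{m|k}$ on HOMFLYPT homology are studied in \cite{CG22,Pop26}, without an identification with Floer homology.

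Our only input from Floer theory is the twisted cube of resolutions of Ozsv\'ath and Szab\'o \cite{OS09,Gil16,BPRW}. Lemma~\ref{lem:markov} is the Markov move computation of \cite{OR18,OR22} with the degrees recorded. The comparison of closed graphs with Hochschild homology is due to \cite{OR20}; we reprove it because we need its multiplicative structure. The substitution $x_i'=(1+\delta_i)x_i$ is the logarithmic diagonal of Kato and Saito \cite{KS04}. Our toric reading of the non-local relations is close to Gilmore's description by ideal quotients \cite{Gil15} and to the lattice ideals of \cite{BPS01}.

\section{Matrix factorization background}

\subsection{Braid kernels}
Let $V=\CC^n$ and $G=\mathrm{GL}(V)$. For a complete flag $F\in\Fl$ let $\mathfrak b_F\supset\mathfrak n_F$ be its Borel subalgebra and nilradical. Put $\tg=\{(X,F):X\in\mathfrak b_F\}$, and let $x_i$ be the eigenvalue of $X$ on $F_i/F_{i-1}$. The reduced space of \cite[\S3.2]{OR22} is the quotient by $G$ of
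\[\cX=\{(X,F,F',Y): X\in\mathfrak b_F,\ Y\in\mathfrak n_{F'}\},\qquad W=\Tr(XY).\]
The entries of $X$ and $Y$ have bidegrees $(1,0)$ and $(-1,2)$. All sheaves and factorizations are equivariant and graded. We usually omit shifts of weight, which are determined by homogeneity.

We use Kn\"orrer periodicity in the following form \cite{Isi13,Hir17}. Let $Z$ be the zero scheme of a regular section $s$ of a vector bundle on a smooth variety. Pull back to the total space of the dual bundle over $Z$, then push forward to the whole total space. This is an equivalence $\kappa$ from $D^b(Z)$ to the category of factorizations of $\langle s,\cdot\rangle$, with fiber coordinates in degree $2$. It is linear over functions on the base.

For $(\cX,W)$ the zero scheme is the Steinberg variety $\St=\tg\times_{\mathfrak g}\tg$. Under $\kappa$ the convolution of \cite{OR18} becomes the convolution $\star$ of sheaves on $\St$, since integrating out the middle copy of $Y$ forces $X$ to preserve the middle flag; compare \cite{AK15}. We call objects of $D^b(\St)$ kernels. The unit $\one$ is the structure sheaf of the diagonal.

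Let $\cB_i$ be the structure sheaf of the locus in $\St$ where $F_j=F'_j$ for $j\ne i$. This locus is the union of the diagonal and a smooth variety $Z_i$. The braid generators are $\cC_i^-=\cO_{Z_i}$ and $\cC_i^+=\cO_{Z_i}(-\Delta)$, where $\Delta$ is the divisor $F_i=F_i'$. There are exact sequences
\begin{equation}\label{eq:skein}
0\to\cC_i^+\to\cB_i\to\one\to0,\qquad 0\to\one\xrightarrow{x_i-x'_{i+1}}\cB_i\to\cC^-_i\to0 .
\end{equation}
The kernels $\cC_i^\pm$ are mutually inverse and satisfy the braid relations \cite{BR12,OR18}, so every braid has a kernel $\cC_\beta$. The projection $Z_i\to\tg$ is a proper birational map of smooth varieties. Base change therefore gives $\cC_i^-\star\cB_i\cong\cB_i$, and hence also $\cC_i^+\star\cB_i\cong\cB_i$.

A resolution $I$ of a braid word singularizes or smooths each crossing. Let $\cB_I$ be the convolution of the $\cB_i$ over the singular crossings. By \eqref{eq:skein}, $\cC_\beta$ is a one-sided twisted complex built from the $\cB_I[-|I|]$, where $|I|$ is the degree of $I$ in the cube of resolutions. Its components of length one are the edge maps. We call the filtration by $|I|$ the cube filtration.

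\subsection{The homology}\label{sec:def}
Let $\cY$ be the quotient by $G$ of the open subset of $\cX\times V$ where the vector $v$ generates $V$ under $X$ and $Y$. It is a smooth variety. For a section $p$ of $V$ let $\iota_p$ denote contraction with $p$ on $\Lambda^\bullet V^*$. Define
\[\Hom_{m|k}(\cF,\cG)=R\Gamma\bigl(\cY,\ \mathcal{H}om(\kappa\cF,\kappa\cG)\otimes(\Lambda^\bullet V^*,\iota_{X^mY^kv})\bigr),\]
with $V^*$ in bidegree $(m-k,2k-1)$. We compute it with locally free factorizations and \v{C}ech cochains, so that these complexes form an $R$-linear dg category. Put
\[\sE_{m|k}(\cF)=\Hom_{m|k}(\one,\cF),\qquad \cA_{m|k}=\sE_{m|k}(\one).\]
The dg algebra $\cA_{m|k}$ acts on $\sE_{m|k}(\cF)$. By \cite[\S3.5]{OR22},
\[\HH_{m|k}(\beta)=H(\sE_{m|k}(\cC_\beta)).\]

Twists by characters and the direction of $\Hom$ vary between the cited papers. With our choices, $\sigma_1^{\pm1}\in\Br_2$ close up to the Koszul complex of $x_1-x_2$ twisted by $\cO$ and $\cO(-1)$. These are the values used to prove Markov invariance in \cite[\S3.6]{OR22}. Reversing the $\Hom$ replaces a link by its mirror image.

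We also need the individual exterior powers, with no shift of degree:
\[\sE^a(\cF)=R\Gamma\bigl(\cY,\mathcal{H}om(\kappa\one,\kappa\cF)\otimes\Lambda^aV^*\bigr).\]
The first Markov move \cite{OR18}, \cite[\S3.1]{OR22} gives $\sE^a(\cC_{\beta\gamma})\simeq\sE^a(\cC_{\gamma\beta})$. This is an adjunction isomorphism, so it preserves degrees.

\subsection{Soergel bimodules}
Let $U\subset\cY$ be the open set where $v$ is cyclic for $X$ alone. Cyclic pairs $(X,v)$ modulo $G$ form the variety $\Spec R^{S_n}$, which is smooth over $\mathfrak g/G$. Its preimage in $\St/G$ is $\Spec(R\otimes_{R^{S_n}}R)$. Pull-back is therefore a monoidal functor from kernels to complexes of $R$-bimodules. It takes $\cB_I$ to the Bott--Samelson bimodule $B_I$, and the edge maps to those of the Rouquier complex.

We write $\Ext^a(R,B)$ for Hochschild cohomology. For $B=B_I$ it is a free $R$-module of finite rank \cite[\S4]{Ras15}, \cite{WW08}. Two elementary lemmas will be used repeatedly.

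\begin{lemma}\label{lem:acyc}
Let $P$ be a complex of free modules in degrees $0,\dots,n$. If the members of a regular sequence $f_1,\dots,f_n$ act on $P$ null-homotopically, then $H^j(P)=0$ for $j<n$.
\end{lemma}
\begin{proof}
The tensor product of $P$ with the Koszul complex of $f$ has $P[n]$ as a direct summand. It is also quasi-isomorphic to $P/(f)P$, which lies in non-negative degrees.
\end{proof}

\begin{lemma}\label{lem:dec}
Let $C$ be a complex of modules with a finite decreasing filtration $C^{\ge p}$. Suppose the $p$-th graded piece has cohomology only in degree $p+c$, for a fixed $c$. Then $C$ is quasi-isomorphic to the complex formed by these cohomology modules and the connecting maps.
\end{lemma}
\begin{proof}
In degree $p+c$ take the elements of $C^{\ge p}$ whose differential lies in $C^{\ge p+1}$. They form a subcomplex which maps quasi-isomorphically to both complexes.
\end{proof}

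\section{Markov moves and $\gl(m)$-homology}

In this section we prove the following two propositions and deduce part (1) of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:pure}
The complex $\sE^a(\cB_I)$ has cohomology only in degree $0$.
\end{proposition}

From now on we identify $\sE^a(\cB_I)$ with this cohomology. Let $\partial_i\in\Ext^1(R,R)$ be the class of the deformation $x_i'=x_i+\eps$, $x_j'=x_j$ for $j\neq i$. Thus $\Ext^\bullet(R,R)=R\otimes\Lambda(\partial_1,\dots,\partial_n)$. Write $\iota_j=\iota_{X^jv}$.

\begin{proposition}\label{prop:hoch}
For every $m\ge0$ there are isomorphisms
\[H^a(\sE_{m|1}(\cB_I))=\sE^a(\cB_I)\cong\Ext^a(R,B_I),\]
natural in $\cB_I$ and compatible with the action of $H(\cA_{m|1})\cong\Ext^\bullet(R,R)$. On these spaces $[\iota_j,\partial_i]=\eta\,x_i^j$, for a fixed sign $\eta$.
\end{proposition}

\subsection{The second Markov move}

\begin{lemma}\label{lem:markov}
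Let $\gamma\in\Br_{n-1}$, and let $\gamma'\in\Br_n$ be $\gamma$ placed on the strands $2,\dots,n$. Then $\sE^a(\cC_{\gamma'})$ is an extension of $\sE^a(\cC_\gamma)\otimes\CC[x_1]$ and $\sE^{a-1}(\cC_\gamma)\otimes\CC[x_1]$, and
\[\sE^a(\cC_{\sigma_1\gamma'})\simeq\sE^a(\cC_\gamma)[-1],\qquad \sE^a(\cC_{\sigma_1^{-1}\gamma'})\simeq\sE^{a-1}(\cC_\gamma).\]
\end{lemma}
\begin{proof}
Let $\Delta\colon\cY_n^\Delta\to\cY$ be the inclusion of the locus $F=F'$. By duality,
\[\sE^a(\cF)=R\Gamma(\cY_n^\Delta,\Delta^!\kappa\cF\otimes\Lambda^aV^*).\]
Passing to $\bar V=V/F_1$ and recording $x_1$ gives a map $\pi\colon\cY_n^\Delta\to\mathbb A^1\times\cY_{n-1}^\Delta$. A point of a fiber is given by the first rows of $X,Y,v$ modulo a change of splitting of $V\to\bar V$. It is stable exactly when this class is non-zero. So $\pi$ is the projectivization of a rank $n$ bundle $(\bar V^*\oplus\bar V^*\oplus\cO)/\bar V^*$, and $\cO(1)=F_1$. The $n-1$ coordinates on the first row of $Y$ have degree $2$. Hence
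\begin{equation}\label{eq:push}
\pi_*\cO=\cO,\qquad\pi_*\cO(-j)=0\ \ (0<j<n),\qquad\pi_*\cO(-n)=\det\bar V^*[n-1].
\end{equation}
The bundle $\Lambda^aV^*$ is an extension of $\Lambda^a\bar V^*$ and $\Lambda^{a-1}\bar V^*(-1)$.

Let $M$ be the pull-back of $\Delta^!\kappa\cC_\gamma$ to $\cY_n^\Delta$. Recall that for a closed embedding $i$ of smooth varieties with normal bundle $N$, the functor $i^!i_*$ has a filtration with graded pieces $-\otimes\Lambda^jN[-j]$.

The factorization $\kappa\cC_{\gamma'}$ is the push-forward, from the locus $F_1=F_1'$, of the pull-back of $\kappa\cC_\gamma$. This locus has normal bundle $\bar V(-1)$. So $\Delta^!\kappa\cC_{\gamma'}$ has graded pieces $M\otimes\Lambda^j\bar V(-j)[-j]$ for $0\le j\le n-1$. By \eqref{eq:push}, only two terms contribute: $j=0$ paired with $\Lambda^a\bar V^*$, and $j=n-1$ paired with $\Lambda^{a-1}\bar V^*(-1)$. This proves the first claim.

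The factorization $\kappa(\cC_1^\pm\star\cC_{\gamma'})$ is pushed forward from the locus $F_1'\subset F_2$, on which $F$ and $F'$ determine the middle flag. Inside this locus $F_1=F_1'$ is a divisor with normal bundle $N_1=(F_2/F_1)(-1)$. Along the divisor, the equation of $Z_1$ becomes $x_1=x_2$. So $\Delta^!\kappa(\cC_1^\pm\star\cC_{\gamma'})$ has graded pieces
\[M\otimes\mathrm{Kos}(x_1-x_2)\otimes\mathcal L_\pm\otimes N_1[-1]\otimes\Lambda^j(V/F_2)(-j)[-j],\qquad0\le j\le n-2,\]
where $\mathcal L_+=N_1^{-1}$ and $\mathcal L_-=\cO$. The Koszul factor eliminates $x_1$. For the sign $+$, only $j=0$ paired with $\Lambda^a\bar V^*$ survives \eqref{eq:push}. For the sign $-$, only $j=n-2$ paired with $\Lambda^{a-1}\bar V^*(-1)$ survives. These give the two stated formulas.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pure}}
We claim that $\sE^a(\cC_\beta)$ has cohomology in degrees $\ge0$ if $\beta$ is a positive word, and in degrees $\le0$ if $\beta$ is a negative word. We use induction on $n$ and then on the length. For $n=1$ we have $\sE^0(\one)=\sE^1(\one)=\CC[x]$.

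If the word is not reduced in $S_n$, braid relations bring it to a form containing $\sigma_i^{\pm2}$. By \eqref{eq:skein} and $\cC_i^\pm\star\cB_i\cong\cB_i$, the kernel $\cC_i^\pm\star\cC_i^\pm$ is an iterated extension of $\one$, $\cC_i^\pm$ and $\cC_i^\pm[\mp1]$. So the claim follows from the claim for shorter words. If the word is reduced, braid relations bring it to a form in which $\sigma_1^{\pm1}$ occurs at most once. After conjugation, Lemma~\ref{lem:markov} lowers $n$. This proves the claim.

By \eqref{eq:skein}, $\cB_I$ is an iterated extension of kernels of positive words, and also an iterated extension of kernels of negative words. The proposition follows.\qed

\subsection{The differential $D_y$}

\begin{lemma}\label{lem:y}
The dg category with morphisms $\Hom_{0|1}$ is $R$-linearly quasi-equivalent to a full subcategory of $D^b(R\otimes R)$, with each kernel going to its bimodule.
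\end{lemma}
\begin{proof}
The complex $\mathcal{H}om(\kappa\cF,\kappa\cG)$ is supported on the critical locus of $W$, where $[X,Y]=0$. The Koszul factor is supported where $Yv=0$. At a stable point with both properties, $v$ is cyclic for $X$. So we may replace $\cY$ by $U$.

On the total space of $V^*$ over $U$, with fiber coordinate $u$ of degree $0$, consider the factorization $\mathcal K$ of $u(Yv)$ given by
\[\mathcal K=(\Lambda^\bullet V,\ \text{contraction with }u+(Yv)\wedge).\]
It resolves the zero section. The action of $V^*$ on $\mathcal K$ by contraction is a quasi-isomorphism of dg algebras from $(\Lambda^\bullet V^*,\iota_{Yv})$ to $\mathcal{E}nd(\mathcal K)$. Hence $\cF\mapsto\kappa\cF\otimes\mathcal K$ is a quasi-fully faithful dg functor to factorizations of
\[W+u(Yv)=\Tr\bigl(Y(X+vu)\bigr).\]

By Kn\"orrer periodicity this category is the derived category of the scheme where $X'=X+vu$ preserves $F'$. The vector $v$ is cyclic for $X'$, and
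\begin{equation}\label{eq:det}
\det(z-X')=\det(z-X)-u\bigl(\mathrm{adj}(z-X)v\bigr).
\end{equation}
So the choice of $u$ amounts to an arbitrary choice of characteristic polynomial for $X'$. A flag preserved by a cyclic matrix is the same as a factorization of its characteristic polynomial into ordered linear factors. Thus the scheme is $\Spec(R\otimes R)$, of the expected dimension. Finally, tensoring with $\mathcal K$ is push-forward from the subscheme $u=0$, which is $\Spec(R\otimes_{R^{S_n}}R)$.
\end{proof}

Let $\Lambda$ be a complete local $\CC$-algebra with maximal ideal $\mathfrak m$. Maurer--Cartan elements of a dg algebra, taken up to gauge, and the complexes twisted by them are invariant under quasi-equivalence. By Lemma~\ref{lem:y}, a Maurer--Cartan element $b\in\cA_{0|1}\widehat\otimes\,\mathfrak m$ therefore gives a flat deformation of the bimodule $R$. Such a deformation is a graph $x_i'=\xi_i$ with $\xi_i\in R\widehat\otimes\Lambda$. The algebra twisted by $b$ has $H^0=R\widehat\otimes\Lambda$. Put
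\[p_i=\mathrm{adj}(x_i-X)v,\qquad\text{so that}\quad Xp_i=x_ip_i.\]

\begin{lemma}\label{lem:homotopy}
The class of $\iota_{p_i}b$ in $R\widehat\otimes\Lambda$ is $\pm\prod_j(x_i-\xi_j)$, with a sign independent of $i$ and $b$.
\end{lemma}
\begin{proof}
Applying the odd derivation $\iota_{p_i}$ to $db+b^2=0$ shows that $\iota_{p_i}b$ is a cocycle of the twisted algebra. Let $h$ be the endomorphism $p_i\wedge$ of $\mathcal K$. Then $[b,h]=\pm\iota_{p_i}b$. By \eqref{eq:det}, $[d,h]=u(p_i)=-\prod_j(x_i-x_j')$. The sum $[d+b,h]$ is a coboundary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hoch}]
Filter $\sE_{m|1}(\cB_I)$ by exterior degree. By Proposition~\ref{prop:pure} the $a$-th graded piece has cohomology $\sE^a(\cB_I)$, in total degree $a$. A differential of the spectral sequence would lower $a$ and raise the total degree, so all of them vanish. This gives the first equality, compatibly with products. The second isomorphism is the case $m=0$ together with Lemma~\ref{lem:y}.

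Lemma~\ref{lem:homotopy} for $\Lambda=\CC[\eps]/\eps^2$ gives $\iota_{p_l}\partial_i=0$ for $l\ne i$, and $\iota_{p_i}\partial_i=\eta\prod_{s\ne i}(x_i-x_s)$. Lagrange interpolation gives
\[X^jv=\sum_l x_l^j\,p_l\Big/\prod_{s\ne l}(x_l-x_s),\]
an identity that holds after clearing denominators. So $\iota_j\partial_i=\eta x_i^j$. The commutation relation is now the Leibniz rule for $\iota_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(1)}
For $k=0$ the bundle $V^*$ has degree $-1$. Filter $\sE_{m|0}(\cC_\beta)$ by $|I|-a$. By Lemma~\ref{lem:dec} and the two propositions, it is quasi-isomorphic to the total complex of the bicomplex $\Ext^\bullet(R,T_\beta)$, whose differentials are $\iota_m$ and the Rouquier differential. The operators $\eta\partial_i$ are null-homotopies for $x_1^m,\dots,x_n^m$. By Lemma~\ref{lem:acyc}, the complex $(\Ext^\bullet(R,B_I),\iota_m)$ is exact except at $a=0$. So $\HH_{m|0}(\beta)$ is the homology of the cube with vertices
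\begin{equation}\label{eq:coker}
\mathrm{coker}\bigl(\iota_m\colon\Ext^1(R,B_I)\to\Ext^0(R,B_I)\bigr).
\end{equation}

Now take the Khovanov--Rozansky factorization of the closed resolution $I$, with potential $x^{m+1}$ \cite{KR08}, and use the crossing conventions of \cite{Ras15}. Its open part is a Koszul resolution of $B_I$ with added homotopies, and the edge maps lift those of $T_\beta$. Replacing the open part by $B_I$ leaves $B_I\otimes\Lambda(\theta_1,\dots,\theta_n)$, with the differentials
\[d_+=\sum_i(x_i'-x_i)\theta_i,\qquad d_-=\pm\sum_i\frac{x_i'^{\,m+1}-x_i^{m+1}}{x_i'-x_i}\,\frac{\partial}{\partial\theta_i}\]
coming from the closing arcs. The homology of $d_+$ is $\Ext^\bullet(R,B_I)$, on which $\theta_i$ acts as $\partial_i$. There $[d_-,\partial_i]=\pm(m+1)x_i^m$.

Over the fraction field of $R$, the bimodule $B_I$ is a sum of graphs of permutations. So $\Ext^\bullet(R,B_I)$ is generically generated by $\Ext^0$ under the $\partial_i$. It is also torsion-free. Both $d_-$ and $\iota_m$ are $R$-linear and vanish on $\Ext^0$, and their commutators with the $\partial_i$ are proportional. Hence $d_-$ is a fixed non-zero multiple of $\iota_m$. The spectral sequence for $d_++d_-$ thus collapses to \eqref{eq:coker}, naturally in $B_I$. So the cube \eqref{eq:coker} is the Khovanov--Rozansky complex.\qed

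\section{Deformation of the unit braid}

In this section $k=1$. We deform the unit $\one$ in $n$ directions so that its morphisms to each $\cB_I$ sit in a single degree. Put $S=R[[\eps_1,\dots,\eps_n]]$, with $\eps_i$ of weight $1-m$. All choices below are made homogeneous.

\begin{proposition}\label{prop:deform}
There are a Maurer--Cartan element $\alpha\in\cA_{m|1}[[\eps]]$ and coordinates $\delta_i\in S$, with $\delta_i\equiv\eps_i \bmod(\eps)^2$, that have the following property. The complex $\sE_{m|1}(\cB_I)[[\eps]]$ twisted by $\alpha$ has cohomology only in degree $n$, and this cohomology is naturally isomorphic to $S\otimes_{R[\delta]}B_I^{(m)}$.
\end{proposition}

We denote the twisted complex by $\sE_{m|1}(\cF)_\alpha$. It is a dg functor of $\cF$.

\subsection{The Maurer--Cartan element}
The transpose of $X^m$ induces a map of Koszul algebras, and so compatible maps of dg algebras and dg modules
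\[\varphi\colon\cA_{m|1}\to\cA_{0|1},\qquad\varphi\colon\sE_{m|1}(\cF)\to\sE_{0|1}(\cF).\]
They satisfy $\iota_p\varphi=\varphi\,\iota_{X^mp}$. Thus $\iota_j(\varphi\partial_i)=\eta x_i^{j+m}$ for all $j$. By the Vandermonde determinant, $\varphi\partial_i=x_i^m\partial_i$. In particular $\varphi$ is injective on $H(\cA_{m|1})$.

The deformations governed by $\cA_{0|1}$ are graphs, so they are unobstructed. Obstruction classes are natural and $\varphi$ is injective on $H^2$. So the deformations governed by $\cA_{m|1}$ are unobstructed too. Working order by order we obtain a Maurer--Cartan element $\alpha$ whose linear term represents $\sum\eps_i\partial_i$. Its image $\varphi\alpha$ defines a graph $x_i'=\xi_i$ with
\[\xi_i\equiv x_i+x_i^m\eps_i\mod(\eps)^2.\]

We have $\iota_{p_i}\varphi\alpha=x_i^m\varphi(\iota_{p_i}\alpha)$, and $\iota_{p_i}\alpha$ is a twisted cocycle. By Lemma~\ref{lem:homotopy}, $x_i^m$ divides $\prod_j(x_i-\xi_j)$ in $S$. For $j\ne i$ the factor $x_i-\xi_j$ is congruent to $x_i-x_j$ modulo $(\eps)$, so it is not a zero divisor on $S/(x_i^m)$. Hence $x_i^m$ divides $\xi_i-x_i$. Put $\delta_i=(\xi_i-x_i)/x_i^m$. Then $S=R[[\delta]]$ and $(\delta)=(\eps)$.

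By Lemma~\ref{lem:y}, $\sE_{0|1}(\cB_I)_{\varphi\alpha}$ is naturally quasi-isomorphic to the Koszul complex of the elements $x_i'-\xi_i$ on $S\otimes_RB_I$, placed in degrees $0,\dots,n$. Its top cohomology is
\[B_S=S\otimes_{R[\delta]}\bigl(B_I[\delta]/(x_i'-x_i-x_i^m\delta_i)_{i=1}^n\bigr).\]

\subsection{Proof of Proposition~\ref{prop:deform}}
Filter $\sE_{m|1}(\cB_I)_\alpha$ by powers of $(\eps)$. The first page is
\[P=\Bigl(\Ext^\bullet(R,B_I)[\eps],\ \sum\eps_i\partial_i\Bigr),\]
a complex of free $R[\eps]$-modules in degrees $0,\dots,n$. The operators $\eta\iota_j$ are null-homotopies for
\[\omega_j=\sum_ix_i^j\eps_i,\qquad j=0,\dots,n-1.\]
Where the $x_i$ take exactly $r$ distinct values, the $\omega_j$ impose $r$ independent linear conditions on $\eps$. So their zero locus has dimension $n$, and its intersection with $\ee=0$ has dimension $n-1$. Thus $\omega$ is a regular sequence on both $R[\eps]$ and $R[\eps]/(\ee)$.

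By Lemma~\ref{lem:acyc}, both $P$ and $P/\ee P$ have cohomology only in degree $n$. Hence $\ee$ is injective on $H^n(P)$. The filtration is complete, so $\sE_{m|1}(\cB_I)_\alpha$ has a single cohomology module $N$, in degree $n$, and $\mathrm{gr}\,N=H^n(P)$. Therefore $N$ is finitely generated over $S$, has no $\ee$-torsion, and satisfies $N/(\eps)N=\sE^n(\cB_I)$.

On $\Lambda^aV^*$ the map $\psi=\ee^m\varphi^{-1}$ is regular, because it equals $\Lambda^{n-a}(X^m)$ under $\Lambda^aV^*\cong\Lambda^{n-a}V\otimes\det V^*$. It is the identity for $a=n$. It intertwines the Koszul differentials and satisfies $\psi(b\,\varphi(c))=\psi(b)c$, since these identities hold where $X$ is invertible. So $\psi$ and $\varphi$ are chain maps between $\sE_{0|1}(\cB_I)_{\varphi\alpha}$ and $\sE_{m|1}(\cB_I)_\alpha$. In degree $n$ they give natural maps
\[B_S\xrightarrow{\ \psi\ }N\xrightarrow{\ \varphi\ }B_S,\qquad\varphi\psi=\ee^m.\]

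Modulo $(\eps)$ the map $\psi$ is the identity of $\sE^n(\cB_I)$, so $\psi$ is surjective by Nakayama's lemma. Its kernel is killed by $\ee^m$, and $N$ has no $\ee$-torsion. So $N$ is the quotient of $B_S$ by its $\ee$-torsion. By definition, $B_I^{(m)}$ is the quotient of $B_I[\delta]/(x_i'-x_i-x_i^m\delta_i)$ by its $\ee$-torsion. Since $S$ is flat over $R[\delta]$, we get $N\cong S\otimes_{R[\delta]}B_I^{(m)}$.\qed

\subsection{Proof of Theorem~\ref{thm:main}(2)}
Apply Lemma~\ref{lem:dec} to the cube filtration. By Proposition~\ref{prop:deform},
\[\sE_{m|1}(\cC_\beta)_\alpha\simeq S\otimes_{R[\delta]}T^{(m)}_\beta[-n].\]
Derived reduction modulo $(\eps)=(\delta)$ gives
\begin{equation}\label{eq:formula}
\sE_{m|1}(\cC_\beta)\simeq T^{(m)}_\beta\otimes^L_{\CC[\delta]}\CC\,[-n]
\end{equation}
as complexes of graded $R$-modules.\qed

The same reduction for a single $\cB_I$ gives natural isomorphisms with Hochschild homology,
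\begin{equation}\label{eq:tor}
\Tor_a^{\CC[\delta]}(B_I^{(m)},\CC)\cong\Ext^{n-a}(R,B_I)\cong\Tor_a^{R\otimes R}(R,B_I).
\end{equation}
An element of weight $w$ on the right has weight $w-ma$ on the left.

\section{Knot Floer homology}

Now let $m=1$ and $q_i=1+\delta_i=x_i'/x_i$. On $B_I$ we have $\prod x_i'=\prod x_i$. So $T_\beta^{(1)}$ is a complex of modules over the coordinate ring of the torus $Q=\{q_1\cdots q_n=1\}$. For a field $\KK\supset\CC$ and a point $q\in Q(\KK)$, let
\[C_\beta(q)=T^{(1)}_\beta\otimes^L_{\CC[Q]}\KK_q\]
be the derived fiber, a complex of graded $\KK[x_1]$-modules. The function $q_1\cdots q_n-1$ is a coordinate transverse to $Q$, and it acts by zero. So \eqref{eq:formula} becomes, up to a shift,
\begin{equation}\label{eq:split}
\sE_{1|1}(\cC_\beta)\simeq C_\beta(1)\otimes\Lambda(\theta).
\end{equation}
Fix a word for $\beta$ with $\ell$ letters, and suppose that $K=L(\beta)$ is a knot. The case $n=1$ is clear, so we assume $\ell\ge1$.

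\begin{proposition}\label{prop:gauge}
For every $q\in Q(\KK)$ we have $C_\beta(q)\simeq C_\beta(1)\otimes_\CC\KK$.
\end{proposition}

\begin{proposition}\label{prop:generic}
Let $\KK=\CC((t))$ and $q^0=(t^{-\ell(n-1)},t^\ell,\dots,t^\ell)$. The homology of $C_\beta(q^0)$ is $\HFK^-(K;\CC)\otimes\KK$. The homology of the cone of $x_1$ on it is $\widehat{\HFK}(K;\CC)\otimes\KK$.
\end{proposition}

Together with \eqref{eq:split}, these two propositions prove Theorem~\ref{thm:main}(3).

\subsection{Toric rings}
Draw the braid in $\ell$ layers. Label the strands above the $j$-th layer by variables $x_{j,i}$, with $x_{0,i}=x_i$ and $x_{\ell,i}=x'_i$. At a given crossing call the incoming variables $z_1,z_2$ and the outgoing ones $z_1',z_2'$, from left to right.

Let $\TT$ be the torus defined by $z_1z_2=z_1'z_2'$ at each crossing and by $x_{j,i}=x_{j-1,i}$ away from the crossings. For the $j$-th crossing put
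\[r_j=\frac{z_1'}{z_1}=\frac{z_2}{z_2'},\qquad L_j=z_1+z_2-z_1'-z_2'=(1-r_j)(z_1-z_2').\]
The $x_i$ and $r_j$ form a basis of the characters of $\TT$. For a resolution $I$, let $\TT_I$ be the subtorus where $r_j=1$ at all smoothed crossings. Let $A_I\subset\CC[\TT_I]$ be the subring generated by the $x_{j,i}$ and the $q_i$.

Let $\Gamma_I$ be the closed oriented graph of the resolution, with edges labeled by the $x_{j,i}$. Its vertices are the singular crossings, a bivalent vertex on every remaining strand of each layer, and a bivalent vertex $P_i$ joining $x_i'$ to $x_i$. For a set $\Omega$ of vertices let $x_{\mathrm{out}(\Omega)}$ and $x_{\mathrm{in}(\Omega)}$ be the products of the edges leaving and entering $\Omega$.

\begin{lemma}\label{lem:toric}
The ring $A_I$ is normal. It is the quotient of $\CC[q_i^{\pm1},x_{j,i}]$ by the relations
\begin{equation}\label{eq:nonlocal}
\Bigl(\prod_{P_i\in\Omega}q_i\Bigr)x_{\mathrm{out}(\Omega)}=x_{\mathrm{in}(\Omega)}\qquad\text{for all }\Omega.
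\end{equation}
\end{lemma}
\begin{proof}
The relations for single vertices generate the lattice of relations among the characters $x_{j,i},q_i$ of $\TT_I$. So two monomials agree on $\TT_I$ exactly when they differ by a combination of these relations, with some integer coefficients $c(P)$. Using the relation $\prod q_i=1$, which is \eqref{eq:nonlocal} for the set of all vertices, we may assume $c\ge0$. Apply \eqref{eq:nonlocal} successively to the sets $\{c\ge1\},\{c\ge2\},\dots$. The exponent of each edge changes monotonically, so it stays non-negative. This gives the presentation.

Suppose a positive power of a Laurent monomial lies in $A_I$. Then its edge exponents have non-negative sum along every directed cycle. Let $c(P)$ be the least sum of exponents along a directed path ending at $P$, the empty path included. Adding $c(\mathrm{tail})-c(\mathrm{head})$ to each edge exponent makes them all non-negative, and changes the character only by a monomial in $q$. So the monomial lies in $A_I$, and $A_I$ is normal.
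\end{proof}

\begin{lemma}\label{lem:CM}
The Koszul complex on $A_I$ of the $L_j$, taken over the singular crossings, is a resolution of $B_I^{(1)}$. The ring $B_I^{(1)}$ is Cohen--Macaulay of pure dimension $n$.
\end{lemma}
\begin{proof}
A normal toric ring is Cohen--Macaulay \cite[\S9.2]{CLS}, and $\dim A_I$ equals $n$ plus the number of singular crossings. The ring $A_I/(L)$ is a quotient of $B_I[q^{\pm1}]$, so it is finite over $R\otimes\CC[Q]$. At each of its points,
\begin{equation}\label{eq:multi}
(q_1x_1,\dots,q_nx_n)\text{ is a permutation of }(x_1,\dots,x_n).
\end{equation}
Consider the stratum where exactly $s$ of the $x_i$ vanish. If $x_i\ne0$, then $x$ determines $q_i$ up to finitely many choices. So the stratum has dimension at most $n$ if $s=0$, and at most $(n-s)+(s-1)=n-1$ if $s>0$.

Thus the $L_j$ cut out the expected dimension. Their Koszul complex is a resolution, $A_I/(L)$ is Cohen--Macaulay of pure dimension $n$, and $\ee$ is not a zero divisor on it. Every edge variable divides $\ee$, so $A_I/(L)$ embeds in $\CC[\TT_I]/(L)=B_I[\ee^{-1}]$. The image is generated by $B_I$ and the $q_i$.
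\end{proof}

\subsection{Proof of Proposition~\ref{prop:gauge}}
Let $A$ be the ring $A_I$ of the resolution in which all crossings are singular. Choose a toric resolution of singularities $Z\to\Spec A$ on which every $r_j$ extends to a morphism to $\mathbb P^1$. Put $D_j=r_j^{-1}(1)$ and $H_j=r_j^{-1}(\infty)$. The divisor $H_j$ is invariant under $\TT$, and $1-r_j$ has divisor $D_j-H_j$. The functions $z_1,z_2'$ vanish on $H_j$, and $L_j$ vanishes on $D_j$.

To the singularization and the smoothing of the $j$-th crossing assign the complexes
\[\mathcal S_j=[\cO\xrightarrow{L_j}\cO],\qquad\mathcal I_j=[\cO(-D_j)\to\cO],\]
in degrees $-1,0$. There is a chain map $\mathcal S_j\to\mathcal I_j$ with components $(L_j,1)$, and a chain map $\mathcal I_j\to\mathcal S_j$ with components $((1-r_j)^{-1},z_1-z_2')$. Let $\mathcal P_j$ be the cocone of the first map if the crossing is positive, and the cone of the second if it is negative. Put $\mathcal P=\bigotimes_j\mathcal P_j$.

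We first show that
\begin{equation}\label{eq:P}
R\Gamma(Z,\mathcal P)\simeq T^{(1)}_\beta .
\end{equation}
Let $J$ be the set of crossings smoothed in $I$. The map $(r_j)_{j\in J}$ is equivariant for a split surjection $\TT\to(\CC^*)^J$. So the preimage of $(\CC^*)^J$ is the product of $(\CC^*)^J$ with the fiber $Z_I=\bigcap_{j\in J}D_j$. Hence the intersection is transversal, and $Z_I$ is a smooth toric variety with torus $\TT_I$. It is proper and birational over $\Spec A_I$. Normal toric varieties have rational singularities \cite[\S11.4]{CLS}, so $R\Gamma(Z_I,\cO)=A_I$.

By Lemma~\ref{lem:CM}, $R\Gamma$ of the $I$-th vertex of the cube $\mathcal P$ is therefore $B_I^{(1)}$, in degree $0$. The edge maps are the quotient map and multiplication by $z_1-z_2'$, as in the Rouquier complex. Lemma~\ref{lem:dec} now gives \eqref{eq:P}.

Next we simplify $\mathcal P_j$. For a positive crossing, cancelling the identity component leaves $[\cO\xrightarrow{L_j}\cO(-D_j)]$. Division by $1-r_j$ identifies this with
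\[[\cO\xrightarrow{z_1-z_2'}\cO(-H_j)].\]
For a negative crossing, the map $\cO_{D_j}\to\cO/(L_j)$ is injective. Its cokernel is the quotient of $\cO$ by the ideal generated by $z_1-z_2'$ and $r_j(z_1-z_2')$. Since $1$ and $r_j$ generate $\cO(H_j)$, the complex $\mathcal P_j$ is quasi-isomorphic to
\[[\cO(H_j)\xrightarrow{z_1-z_2'}\cO].\]

Let $\mathbb S\subset\TT$ be the subtorus given by $z_1=z_2'$ and $z_2=z_1'$ at every crossing. It is a copy of $(\CC^*)^n$, and it rescales each strand of the braid separately. Each function $z_1-z_2'$ is an eigenfunction of $\mathbb S$. So both simplified complexes are invariant, up to isomorphism, under translation by any $s\in\mathbb S(\KK)$. Hence so is $\mathcal P$.

Translation by $s$ preserves weights. It multiplies $x_1$ by $s_1$ and $q_i$ by $s_{\tau(i)}/s_i$, where $\tau(i)$ is the starting position of the strand that ends at position $i$. For a knot, $\tau$ is an $n$-cycle. So the elements with $s_1=1$ act transitively on $Q(\KK)$. By \eqref{eq:P}, all the derived fibers $C_\beta(q)$ are isomorphic.\qed

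\subsection{Proof of Proposition~\ref{prop:generic}}
We recall the twisted cube of resolutions. Take the closed layered diagram, with base point $P_1$ and without the vertices $P_2,\dots,P_n$. Put a variable $U_\lambda$ on each edge $\lambda$. To a resolution assign the quotient of $\KK[U]$ by two kinds of relations:
\begin{itemize}
\item at each singular crossing, $t$ times the sum of the outgoing variables equals the sum of the incoming variables;
\item $t^{|\Omega|}U_{\mathrm{out}(\Omega)}=U_{\mathrm{in}(\Omega)}$ for every set $\Omega$ of vertices not containing $P_1$, where $|\Omega|$ counts singular crossings twice.
\end{itemize}
At a positive crossing the edge map is the quotient map. At a negative crossing it is multiplication by $tU_{\mathrm{out,left}}-U_{\mathrm{in,right}}$. The variables have $(A,M)=(-1,-2)$, and the differential has $(A,M)=(0,-1)$.

\begin{theorem}[\cite{OS09,Gil16,BPRW}]\label{thm:cube}
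The homology of this cube is $\HFK^-(K;\CC)\otimes\KK$. After setting the variable of the edge leaving $P_1$ to zero, the homology is $\widehat{\HFK}(K;\CC)\otimes\KK$.
\end{theorem}

Both statements are due to Ozsv\'ath and Szab\'o, and Gilmore adapted them to layered diagrams. The signs needed in characteristic zero are supplied in \cite{BPRW}. The reduced half of Theorem~\ref{thm:main}(3) and Corollary~\ref{cor:ss} use only the second statement.

Substitute $x_{j,i}=t^jU_{j,i}$. This removes $t$ from the relations inside the braid, and turns the identifications along the closing arcs into $x_i'=t^\ell x_i$ for $i\ge2$. Once $\prod q_i=1$, the relations \eqref{eq:nonlocal} for $\Omega$ and for its complement are equivalent. So we may assume $P_1\notin\Omega$. Eliminating the vertices $P_2,\dots,P_n$ changes the remaining relations only by monomial factors, and each relation in the list above arises with factor $1$. By Lemmas~\ref{lem:toric} and~\ref{lem:CM}, the cube of Theorem~\ref{thm:cube} is thus the termwise fiber $T_\beta^{(1)}\otimes_{\CC[Q]}\KK_{q^0}$.

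It remains to see that this fiber is the derived fiber. No product of a proper non-empty subset of the $q_i^0$ equals $1$. So a solution of \eqref{eq:multi} either has $x=0$, or has all $x_i\ne0$ and an $n$-cycle as its permutation. Hence the fiber of $\Spec B_I^{(1)}$ over $q^0$ has dimension at most $1$, and its intersection with $x_1=0$ has dimension at most $0$. By Lemma~\ref{lem:CM}, the $n-1$ equations of $q^0$ in $Q$, followed by $x_1$, have no higher Koszul homology on $B_I^{(1)}\otimes\KK$. So the termwise fiber is $C_\beta(q^0)$, and its quotient by $x_1$ is the cone of $x_1$.\qed

\subsection{Proof of Corollary~\ref{cor:ss}}
By Propositions~\ref{prop:gauge} and~\ref{prop:generic}, the cone of $x_1$ on $C_\beta(1)$ has homology $\widehat{\HFK}(K;\CC)$. Give it the cube filtration. As in \eqref{eq:split}, there is a natural isomorphism
\[\Tor^{\CC[Q]}(B_I^{(1)},\CC)\otimes\Lambda(\theta)\cong\Tor^{\CC[\delta]}(B_I^{(1)},\CC).\]
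By \eqref{eq:tor} the right side is the Hochschild homology of $B_I$, which is free over $R$. So the second page, tensored with $\Lambda(\theta)$, is the homology of the complex $\Tor^{R\otimes R}(R,T_\beta)/x_1$.

The element $\sum(x_i'-x_i)$ acts by zero on every $B_I$. So this homology is also the reduced HOMFLYPT homology tensored with $\Lambda(\theta)$ \cite[\S2]{Ras15}. After the regrading in \eqref{eq:tor}, the two generators $\theta$ have the same three degrees. Cancelling this factor in the Poincar\'e polynomials identifies the second page. The differentials preserve the weight and raise $|I|-a$ by one, which gives the stated degrees.\qed

\section{Evaluation of the trefoil and final remarks}

\subsection{Trefoil}
For $n=2$ put $q=q_1$. The bimodule $B$ of a singular crossing has
\[B^{(1)}=\CC[x_1,x_2,q^{\pm1}]/\bigl((q-1)(x_2-qx_1)\bigr).\]
The complex of $\sigma_1^3$ is homotopy equivalent to
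\[B^{(1)}\xrightarrow{x_1-x_2/q}B^{(1)}\xrightarrow{(1-q)x_1}B^{(1)}\longrightarrow R .\]
Its cohomology is $\CC[x_1,q^{\pm1}]$ in the first place and $\CC[q^{\pm1}]$ in the third. Every fiber is therefore $\CC[x_1]\oplus\CC$, with generators of bidegrees $(2,0)$ and $(0,2)$. Up to the overall shift, this is $\HFK^-$ of the right-handed trefoil.

\subsection{Conjectures}
Knot Floer homology is symmetric under $(A,M)\mapsto(-A,M-2A)$. So for a knot, $\overline{\HH}_{1|1}$ is symmetric, up to a shift, under the regrading $(w,d)\mapsto(-w,d+2w)$, which exchanges the degrees of $x$ and $y$. This is the case $m=1$ of Conjecture 4.2.2 of \cite{OR22}, read for reduced homology. The unreduced homology of the unknot has no such symmetry. We have not proved the symmetry for $m\ge2$, and we give no description of $\HH_{m|k}$ for $k\ge2$.

Parts (1) and (2) of Theorem~\ref{thm:main} hold for all links, but we have proved part (3) only for knots. For a link with several components, $\mathbb S$ does not act transitively on $Q$, and the fiber at $q=1$ can differ from the generic one. A version of Theorem~\ref{thm:cube} with coefficients in $\CC[Q]$ should give the following.

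\begin{conjecture}
For every braid $\beta$, the complex $C_\beta(1)$ computes the link Floer homology $\mathrm{HFL}^-(L(\beta);\CC)$ with collapsed Alexander grading.
\end{conjecture}

\end{document}
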